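\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Hyperbolic gamma renormalization for Harper's equation]
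{Hyperbolic gamma renormalization for Harper's equation: exact central exponents and the golden mean}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47B36, 37C30, 33E30, 11R42}
\keywords{Critical almost Mathieu operator, Hofstadter butterfly, density of states, hyperbolic gamma function, Stark unit}

\begin{abstract}
We determine the scaling exponent of the density of states of the critical almost Mathieu operator at the center of its spectrum, for every quadratic irrational frequency. The exponent equals $\log\eps/\log\lambda$, where $\eps$ is a unit of the quadratic field and $\lambda$ is an algebraic number. We realize $\lambda$ as the leading eigenvalue of a transfer operator built from hyperbolic gamma functions, and we show that it solves a quadratic equation whose coefficients are polynomials in Stark--Shintani invariants. For the golden mean we obtain $\eps=\varphi^3$ and $\lambda=\varphi^4+\sqrt{\varphi^8+\varphi^3}$, where $\varphi=(1+\sqrt5)/2$. This identifies the exponent $0.547$ observed numerically in the 1980s and confirms the value predicted by a polynomial of Koch and Koci\'c. The exponent at the edge of the spectrum remains conjectural.
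\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Harper's equation is the eigenvalue problem for the critical almost Mathieu operator
\[
 (H_{\alpha,\theta}f)_n=f_{n+1}+f_{n-1}+2\cos2\pi(\theta+n\alpha)\,f_n
 \qquad\text{on }\ell^2(\Z).
\]
Its spectra, drawn against $\alpha$, form the Hofstadter butterfly. For irrational $\alpha$, let $dN$ be the density of states measure, and put
\[
 \cN(E)=dN([-E,E]).
\]
In this paper we find the rate at which $\cN(E)$ tends to zero when $\alpha$ is a quadratic irrational.

The self-similarity of the spectrum at such frequencies has been studied numerically since the work of Ostlund and Pandit \cite{OP}. For the golden mean $\alpha=\varphi^{-1}$, Tang and Kohmoto \cite{TK} found two extreme local exponents of $dN$. Koch and Koci\'c \cite{KK,Koch21} computed the corresponding scaling factors to high precision and recognized them as algebraic numbers.
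\begin{enumerate}
\item \textbf{The center of the spectrum.} The exponent is about $0.547$. The energy scaling factor over six Fibonacci steps is about $196.3$, and it appears to be the largest root of
\begin{equation}\label{eq:P6}
 z^4-196z^3-58z^2-4z+1 .
\end{equation}
\item \textbf{The edge of the spectrum.} The exponent is about $0.421$. The factor over three steps is about $30.79$, and it appears to be the largest root of $z^4-30z^3-24z^2-10z-1$.
\end{enumerate}
On the rigorous side, Jitomirskaya and Krasovsky \cite{JK} proved that the spectrum has Hausdorff dimension at most $1/2$. Koch constructed a renormalization fixed point for the edge with computer assistance \cite{Koch21}, and proved a scaling limit for the transfer matrices at zero energy \cite{Koch23}. To our knowledge, the value of neither exponent has been proved, and no exact exponent was known at any quadratic frequency.

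We settle the problem at the center. For every quadratic irrational $\alpha$ we prove that $\cN(E)$ equals $E^\kappa$ up to logarithmic factors, where $\kappa$ is a ratio of logarithms of algebraic numbers (Theorem~\ref{thm:main}). For the golden mean,
\[
 \kappa=\frac{3\log\varphi}{\log\bigl(\varphi^4+\sqrt{\varphi^8+\varphi^3}\,\bigr)}=0.5468\ldots,
\]
and the square of the number inside the lower logarithm is the largest root of \eqref{eq:P6}.

The key idea comes from the construction of near-group fusion categories by He, Liu, Lu, Palcoux and Ren \cite{HLLPR}. When the ratio of the periods of the hyperbolic gamma function is a quadratic unit, its two shift equations agree along an arithmetic progression, and integrals of the function collapse to finite sums. Related identities were found by Radchenko and Wheeler \cite{RW}, Huang \cite{Huang}, and Gannon, Schopieray and Yadav \cite{GSY}. In our setting, one shift equation is the zero-energy equation of Harper's operator, and the other is its renormalization. The collapse to a finite sum then computes the trace of the renormalization map on a space of dimension at most two. For general $\alpha$, the terms are algebraic by a theorem of \cite{RW}. For the golden mean, we evaluate them by the residue method of \cite{HLLPR}.

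Several other ingredients have predecessors. Garoufalidis, Radchenko and Wheeler \cite{GRW} study traces of quantum modular cocycles at hyperbolic matrices, and our trace formula is of that kind. We derive it from transfer operators, in the manner of Ruelle \cite{Ruelle}, because this preserves positivity. The product form of the zero-energy solution appears in \cite{HKW}. Exact renormalization by minimal meromorphic solutions of difference equations goes back to Buslaev and Fedotov \cite{BF}. Growth constants for sums of sine products at quadratic irrationals were shown to exist by Aistleitner and Borda \cite{AB}.

The paper is arranged as follows. Section~\ref{sec:system} defines the renormalization system, states the main theorem, and constructs the transfer operators. Section~\ref{sec:transfer} reduces their leading eigenvalue to a finite-dimensional quotient. Section~\ref{sec:dos} relates this eigenvalue to the density of states. Finally, Section~\ref{sec:arith} proves algebraicity, treats the golden mean, and records the conjecture at the edge.

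\section{The renormalization system for quadratic frequencies}\label{sec:system}

Throughout, $\T=\R/\Z$, $e_n(x)=e^{2\pi inx}$, $s(x)=4\sin^2\pi x$, and $\Lambda_\beta=\Z+\beta\Z$. The sign $\equiv$ denotes congruence modulo $1$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{The system and the main theorem}

\begin{definition}[Renormalization system]\label{def:system}
A \emph{datum} is a real triple $D=(\beta,a,b)$ with $\beta$ irrational, $b-a\notin\Lambda_\beta$ and $2(b-a)\in\Lambda_\beta$. Its \emph{renormalization} and its \emph{flip} are the data
\[
 D'=\Bigl(-\frac1\beta,\ \frac{a+1}\beta,\ \frac{b-1}\beta\Bigr),
 \qquad D^\flat=(-\beta,b,a).
\]
A \emph{system} for $\alpha$ is an eventually periodic sequence of data $D_k=(\beta_k,a_k,b_k)$, $k\ge0$, satisfying
\begin{gather*}
 0<\beta_k<1,\qquad 1<b_k-a_k<2,\qquad \beta_0\equiv2\alpha,\qquad b_0-a_0\equiv\alpha,\\
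 D_{k+1}\equiv D_k'\quad\text{or}\quad D_{k+1}\equiv(D_k')^\flat .
\end{gather*}
The system is \emph{direct} if no flip is used.
\end{definition}

Suppose that $(\beta_k)$ has period $P$ for $k\ge k_0$, and put
\[
 \ell_k=(\beta_0\cdots\beta_{k-1})^{-1},\qquad \eps=\ell_{k_0+P}/\ell_{k_0}>1 .
\]
Since $\Lambda_{\beta_{k+1}}=\beta_k^{-1}\Lambda_{\beta_k}$, multiplication by $\eps$ preserves $\Lambda_{\beta_{k_0}}$. Hence $\eps$ is a unit of $\Q(\alpha)$, with conjugate $\pm\eps^{-1}$.

\begin{lemma}\label{lem:finite}
Let $(\beta_k)$ be as above. If $y_k\in\frac12\Lambda_{\beta_k}$ is bounded and $y_{k+1}-y_k/\beta_k$ takes finitely many values, then $y_k$ takes finitely many values. Every quadratic irrational $\alpha$ has a direct system.
\end{lemma}
\begin{proof}
The Galois conjugates satisfy $y^*_{k+P}=\pm\eps^{-1}y_k^*+O(1)$, so they are bounded too. This leaves finitely many lattice points. For the second claim, start with $a_0=0$ and always choose $a_k\in[0,1)$. The $\beta_k$ follow the minus continued fraction of $2\alpha$, which is eventually periodic. By the first claim, $a_k$ and $b_k$ take finitely many values. Since $D_k$ determines $D_{k+1}$, the sequence is eventually periodic.
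\end{proof}

\begin{theorem}\label{thm:main}
Let $\alpha$ be a real quadratic irrational. There are a unit $\eps>1$ of $\Q(\alpha)$ and a real algebraic number $\lambda\ge\eps$ such that, for all small $E>0$,
\begin{equation}\label{eq:main}
 cE^\kappa\le\cN(E)\le E^\kappa\Bigl(\log\frac1E\Bigr)^{C},
 \qquad \kappa=\frac{\log\eps}{\log\lambda}.
\end{equation}
For $\alpha=\varphi^{-1}$ one may take $\eps=\varphi^3$ and $\lambda=\varphi^4+\sqrt{\varphi^8+\varphi^3}$.
\end{theorem}
\begin{proof}
Combine Theorems~\ref{thm:dos}, \ref{thm:algebraic} and~\ref{thm:golden}.
\end{proof}

\subsection{An explicit construction from hyperbolic gamma functions}

Let $\gamma=\gamma_\beta$ be the hyperbolic gamma function with periods $1$ and $\beta$, and put $\Omega=1+\beta$. We use the following standard properties \cite{BSS,HLLPR}:
\begin{equation}\label{eq:gamma}
 \gamma(z+\beta)=2\sin(\pi z)\gamma(z),\qquad
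 \gamma(z+1)=2\sin(\pi z/\beta)\gamma(z),\qquad
 \gamma(z)\gamma(\Omega-z)=1 .
\end{equation}
The poles of $\gamma$ are the points $-i-j\beta$ and its zeros are the points $\Omega+i+j\beta$, for integers $i,j\ge0$. It is real on $\R$ and positive on $(0,\Omega)$. In vertical strips, $|\gamma(x+iy)|\asymp\exp(\pi|y|(x-\Omega/2)/\beta)$ as $|y|\to\infty$.

To a datum we attach the difference operator
\[
 (\delta_Dh)(x)=s(x-a)h(x+\beta)-s(x-b)h(x)
\]
on functions on $\T$. It depends only on $D$ modulo $1$, and
\begin{equation}\label{eq:flip}
 \delta_Dh=-\delta_{D^\flat}\bigl(h(\cdot+\beta)\bigr).
\end{equation}

Now let $0<\beta<1$ and $1<b-a<2$. Define
\[
 u(x)=\gamma(x-a)^2\gamma(b-x)^2,\qquad
 u_1(x)=\gamma(x-a)^2\gamma(b+\beta-1-x)^2 .
\]
These are analytic and nonnegative on $(a,b)$ and $(a,b+\beta-1)$, respectively. Choose $\sigma$ close to $(a+b-1)/2$, and a narrow nonnegative bump function $\vartheta$ of Gevrey class $2$ and integral $1$. Put
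\[
 \chi=\mathbf 1_{[\sigma,\sigma+1]}*\vartheta,\qquad
 \chi_1=\mathbf 1_{[\sigma,\sigma+\beta]}*\vartheta .
\]
The translates of $\chi$ by $\Z$ sum to $1$, and so do the translates of $\chi_1$ by $\beta\Z$. For functions on $\T$, define
\begin{equation}\label{eq:LM}
 (Lr)(\xi)=\sum_{x\in\beta\xi+\beta\Z}\chi(x)u(x)r(x),\qquad
 (Mh)(\xi)=\sum_{x\in\beta\xi+\beta\Z}\chi_1(x)u_1(x)h(x).
\end{equation}

\begin{proposition}[Exact renormalization]\label{prop:intertwine}
We have $L\delta_D=\delta_{D'}M$. Moreover, $L$ preserves both nonnegativity and strict positivity.
\end{proposition}
\begin{proof}
Put $F(x)=\gamma(x-a)^2\gamma(b+\beta-x)^2h(x)$. The first shift equation gives $u\,\delta_Dh=F(\cdot+\beta)-F$. The second gives
\[
 F(x)=s\Bigl(\frac{x+1-b}\beta\Bigr)u_1(x)h(x),\qquad
 F(x+1)=s\Bigl(\frac{x-a}\beta\Bigr)u_1(x)h(x).
\]
Since $\chi(x-\beta)-\chi(x)=\chi_1(x-1)-\chi_1(x)$, summation by parts yields
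\[
 (L\delta_Dh)(\xi)=s\Bigl(\xi-\frac{a+1}\beta\Bigr)(Mh)\Bigl(\xi-\frac1\beta\Bigr)
 -s\Bigl(\xi-\frac{b-1}\beta\Bigr)(Mh)(\xi).
\]
This is the first claim. The function $u$ has no zero in $(b-\Omega,a+\Omega)$, an interval of length greater than $2\beta$ centered at $(a+b)/2$. Thus $\chi u>0$ on an interval longer than $\beta$, and this interval meets every coset of $\beta\Z$.
\end{proof}

Fix a system, and choose its cutoffs periodically in $k$. Let $L_k$ and $M_k$ be the operators attached to $D_k$. At a step with a flip, we replace $M_kh$ by $-(M_kh)(\cdot-1/\beta_k)$. By \eqref{eq:flip}, we then have $L_k\delta_{D_k}=\delta_{D_{k+1}}M_k$ for every $k$. With $P$ a period of the system from $k_0$ on, put
\begin{equation}\label{eq:period}
 \cL=L_{k_0+P-1}\cdots L_{k_0},\qquad \cM=M_{k_0+P-1}\cdots M_{k_0},\qquad \delta=\delta_{D_{k_0}} .
\end{equation}
Thus $\cL\delta=\delta\cM$.

\section{Transfer operators and their traces}\label{sec:transfer}

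In this section we write $(\beta,a,b)=D_{k_0}$, except in the first lemma. Let $\cH$ be the Hilbert space of functions on $\T$ with
\[
 \sum_{n\in\Z}|\hat r(n)|^2\exp\bigl(2|n|^{1/3}\bigr)<\infty .
\]

\subsection{Traces as finite sums}

A \emph{cycle} of length $jP$ is a real sequence $(x_k)$, indexed by $k_0\le k<k_0+jP$ and extended periodically, with $x_{k+1}\equiv x_k/\beta_k$. Only finitely many cycles of a given length have all $x_k\in[a_k,b_k]$.

\begin{lemma}\label{lem:trace}
The operators $L_k$ and $M_k$ are of trace class on $\cH$, and
\begin{equation}\label{eq:trace}
 \tr\cL^j=\frac1{1-\eps^{-j}}\sum_{\text{cycles of length }jP}\ \prod_k\chi_k(x_k)u_k(x_k).
\end{equation}
The same formula holds for $\cM^j$, with the weights $\chi_1u_1$. At a step with a flip, the weight acquires a sign $-1$ and the congruence becomes $x_{k+1}\equiv(x_k+1)/\beta_k$.
\end{lemma}
\begin{proof}
The $n$th Fourier coefficient of $Le_m$ is $\beta^{-1}\widehat{\chi u}(t)$, where $t=n/\beta-m$. Gevrey regularity gives
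\begin{equation}\label{eq:decay}
 |\widehat{\chi u}(t)|\le C\exp(-c|t|^{1/2}).
\end{equation}
Also $|n|^{1/3}\le\beta^{1/3}(|m|^{1/3}+|t|^{1/3})$. Hence the matrix entries of $L$ in the normalized Fourier basis are absolutely summable, and $L$ is of trace class. The same applies to $M$.

The function $\cL^jr$ is the periodization of a finite sum of terms $w(\xi)r(\eps^{-j}\xi+y)$, with $w$ smooth and compactly supported on $\R$. By Poisson summation, the diagonal Fourier entries of one term add up to $(1-\eps^{-j})^{-1}\sum w(\xi)$, where the sum runs over the solutions of $\eps^{-j}\xi+y\equiv\xi$. These solutions are the cycles. The proof for $\cM^j$ is the same.
\end{proof}

\subsection{Reduction to dimension two}

Let $\cR$ be the closure of $\delta\cH$, and let $\overline\cL$ be the operator induced by $\cL$ on $\cH/\cR$.

\begin{proposition}\label{prop:quotient}
The operator $\delta$ is injective on $\cH$, and $\dim\cH/\cR\le2$. For all $j\ge1$,
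\begin{equation}\label{eq:lefschetz}
 \tr\overline\cL{}^{\,j}=\tr\cL^j-\tr\cM^j .
\end{equation}
If $g\in\cR$ and $(\cL-\mu)g\in\delta\cH$ for some $\mu\ne0$, then $g\in\delta\cH$.
\end{proposition}
\begin{proof}
Suppose $\delta h=0$. Then $h(a)=0$, and inductively $h(a-n\beta)=0$ for all $n\ge0$, because this orbit avoids $b$. By continuity, $h=0$.

The function $\delta e_n$ is a combination of $e_{n-1},e_n,e_{n+1}$. Its two outer coefficients are nonzero because $b-a\notin\Lambda_\beta$. Hence $e_0$ and $e_1$ span the trigonometric polynomials modulo $\delta\cH$, and so they span $\cH/\cR$.

For $\mu\ne0$, let $Q$ and $Q_1$ be the Riesz projections at $\mu$ of $\cL|_\cR$ and $\cM$. They have finite rank, and $Q\delta=\delta Q_1$. Since $\delta:\cH\to\cR$ is injective with dense range, it maps the range of $Q_1$ isomorphically onto that of $Q$. Thus $\cL|_\cR$ and $\cM$ have the same nonzero eigenvalues with multiplicity, and Lidskii's theorem gives \eqref{eq:lefschetz}. Finally, suppose $(\cL-\mu)g=\delta h$. Then $Qg\in\delta\cH$, and $(1-Q)g=\delta(\cM-\mu)^{-1}(1-Q_1)h$, where the inverse is taken on $\ker Q_1$.
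\end{proof}

\subsection{The leading eigenvalue}

Call a probability measure on $\T$ \emph{conformal} if it annihilates $\delta h$ for every continuous $h$.

\begin{proposition}\label{prop:perron}
The spectral radius $\lambda$ of $\cL$ is positive and is an eigenvalue of $\overline\cL$. There are a conformal measure $\nu$ with $\cL^*\nu=\lambda\nu$ and a nonzero $h_*\ge0$ in $\cH$ with $\cL h_*=\lambda h_*$. For $k=k_0+jP$ with $j\ge2$, the function $r_k=L_{k-1}\cdots L_01$ satisfies
\begin{equation}\label{eq:growth}
 c\lambda^jh_*\le r_k\le j^C\lambda^j .
\end{equation}
\end{proposition}
\begin{proof}
If there were no conformal measure, the Hahn--Banach theorem would give a real continuous $h$ with $\delta h>0$ everywhere. Then $h(b+\beta)>0$, and $h(x)>0$ implies $h(x+\beta)>0$. So $h\ge0$ by density, which contradicts $\delta h(a)>0$.

The support of a conformal measure contains $x+\beta$ whenever it contains $x\ne a$, and contains $x-\beta$ whenever it contains $x\ne b$. Since $a$ and $b$ lie on different orbits, the support contains a half-orbit. It is therefore all of $\T$.

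The map $\nu\mapsto\cL^*\nu/\nu(\cL1)$ preserves the compact convex set of conformal measures. By the Schauder--Tychonoff theorem, there is a conformal $\nu$ with $\cL^*\nu=\lambda_0\nu$ and $\lambda_0>0$. Hence $\lambda>0$, and the Krein--Rutman theorem supplies $h_*$. Since $\nu(h_*)>0$, we get $\lambda=\lambda_0$. The functional $\nu$ vanishes on $\cR$, so $\lambda$ is an eigenvalue of $\overline\cL$.

The function $r_{k_0}$ is strictly positive, so it dominates a multiple of $h_*$. This gives the lower bound in \eqref{eq:growth}. The upper bound holds because $\cL$ is compact.
\end{proof}

\section{Evaluating the density of states}\label{sec:dos}

\subsection{The chiral gauge}

Put $t_n=2\sin\pi(\theta+n\alpha)$, and let
\[
 (Jf)_n=t_nf_{n+1}+t_{n-1}f_{n-1}.
\]
The operator $J$ has the same density of states as $H_{\alpha,\theta}$ \cite{JK}. Indeed, let $S$ be the shift and $W$ the multiplication by $e^{\pi i(\theta+n\alpha)}$. Then $J=X+X^*+Y+Y^*$, where $X=-iSW$ and $Y=iSW^*$. These satisfy $XY=e^{2\pi i\alpha}YX$, and the trace per site of $X^iY^j$ vanishes unless $i=j=0$. So the two operators have the same moments.

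We discard a countable set of phases $\theta$, so that no sine below vanishes on the orbits considered. Define
\[
 \psi_0=1,\qquad t_{2n}\psi_n+t_{2n+1}\psi_{n+1}=0,\qquad
 w_n=\psi_n^2,\qquad v_n=\frac1{t_{2n}^2w_n}.
\]
Placed on the even sites, $\psi$ is a zero-energy solution for $J$.

A positive sequence $(w_n)$ is a \emph{weight} for $D=(\beta,a,b)$ at $x$ if
\[
 w_{n+1}\,s\bigl(x+(n+1)\beta-b\bigr)=w_n\,s(x+n\beta-a).
\]
Reversing the index turns it into a weight for $D^\flat$ at $x$. Our sequence $w$ is a weight for $D_0$ at $\theta+a_0$, and $v$ is a weight for $D_0$ at $\theta+a_0+\alpha$.

\subsection{Renormalized weights}

Let $\tau_k\in[0,1)$ be defined by $\tau_0\equiv\alpha$ and $\tau_{k+1}\equiv\tau_k/\beta_k$. By Lemma~\ref{lem:finite}, it takes finitely many values. By induction, $b_k-a_k\pm\tau_k\in\Lambda_{\beta_k}$. Let $\mathcal S$ be the multiplicative group generated by the translates of $s$.

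\begin{lemma}\label{lem:weights}
Let $x_0,\dots,x_k\in[0,2]$ satisfy $x_0\equiv\theta+a_0$ and $x_{i+1}\equiv x_i/\beta_i$, and put $\xi_m=x_k+m\beta_k$. There are weights $w^{(k)}$ and $v^{(k)}$ for $D_k$, at $x_k$ and $x_k+\tau_k$, with the following properties.
\begin{enumerate}
\item There are numbers $\chi_{m,n},\chi'_{m,n}\ge0$ with $\sum_m\chi_{m,n}=\sum_m\chi'_{m,n}=1$ and
\[
 \sum_n\chi_{m,n}w_n=w^{(k)}_m\,r_k(\xi_m),\qquad
 \sum_n\chi'_{m,n}v_n=v^{(k)}_m\,r_k(\xi_m+\tau_k).
\]
They vanish unless $|n\mp m\ell_k|\le C_0\ell_k$. The sign depends only on $k$, and $C_0$ depends only on the system.
\item We have $w^{(k)}_mv^{(k)}_m=R_k(\xi_m)$, where $R_k$ lies in a finite subset of $\mathcal S$ that depends only on the system.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider one step, with datum $D$ and a weight $w$ at $x$. By the first shift equation, $n\mapsto u(x-m+n\beta)$ is also a weight at $x$, for each $m\in\Z$. Hence
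\[
 w_n=u(x-m+n\beta)\,\widetilde w_m
\]
for a number $\widetilde w_m$ independent of $n$. The second shift equation gives
\[
 \frac{u(y)}{u(y-1)}=\frac{s((y-1-a)/\beta)}{s((y-b)/\beta)},
\]
which says that $\widetilde w$ is a weight for $D'$ at $x/\beta$. By \eqref{eq:LM},
\[
 \sum_n\chi(x-m+n\beta)\,w_n\,r(x+n\beta)=\widetilde w_m\,(Lr)\Bigl(\frac{x-m}\beta\Bigr).
\]
The cutoffs on the left sum to $1$ over $m$, and vanish unless $|n\beta-m|\le C$. Iterating, and using $\ell_1+\dots+\ell_k\le C\ell_k$, proves (1).

For (2), we have $R_0=1/s(\cdot-a_0)$. Suppose that $w_nv_n=R(x+n\beta)$ with $R\in\mathcal S$. In the product
\[
 u(y)u(y+\tau)=\bigl[\gamma(y-a)\gamma(b-y-\tau)\bigr]^2\,\bigl[\gamma(y+\tau-a)\gamma(b-y)\bigr]^2,
\]
the two arguments in each bracket have their sum in $\Lambda_\beta$. By \eqref{eq:gamma}, the product equals $R'(y)/\widetilde R(y/\beta)$, for some $R',\widetilde R\in\mathcal S$ determined by $D$ and $\tau$. Thus
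\[
 \widetilde w_m\widetilde v_m=\frac{R(x+n\beta)}{R'(x+n\beta)}\,\widetilde R\Bigl(\frac{x-m}\beta\Bigr).
\]
The left side does not depend on $n$, so $R/R'$ is constant. The constant is $1$ because $\int_\T\log s=0$. Hence $\widetilde R$ is the next function $R_k$.
\end{proof}

\subsection{The scaling law}

\begin{theorem}\label{thm:dos}
For any system for $\alpha$, the spectral radius $\lambda$ of $\cL$ satisfies $\lambda\ge\eps$, and \eqref{eq:main} holds.
\end{theorem}
\begin{proof}
Let $k=k_0+jP$ with $j$ large, so that $\ell_k\asymp\eps^j$. Put $N=\lfloor\ell_k\rfloor$. The proof has three steps.

\medskip
\noindent\textbf{Step 1: sums over one window.}
Put $A=\sum_{0\le n<N}w_n$ and $B=\sum_{0\le n<N}v_n$. Fix an interval of phases of length $1/(8\pi\ell_k)$. Over this interval, the points $x_i$ of Lemma~\ref{lem:weights} can be chosen as affine functions of $\theta$, starting in $[0,1)$ at the left endpoint. Then $x_k$ sweeps an interval of length $1/(8\pi)$.

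The function $R_k$, and the ratios $w^{(k)}_m/w^{(k)}_0$ and $v^{(k)}_m/v^{(k)}_0$ for $|m|\le C_0+1$, are functions of $x_k$ from a fixed finite subset of $\mathcal S$. So the interval contains a phase at which all of them are at most $C$. Call such a phase \emph{good}. At a good phase, Lemma~\ref{lem:weights} and \eqref{eq:growth} give
\begin{equation}\label{eq:AB}
 \sqrt{AB}\le j^{C_1}\lambda^j .
\end{equation}
Since $w_nv_n\ge1/4$, the Cauchy--Schwarz inequality gives $\sqrt{AB}\ge N/2$. Hence $\lambda\ge\eps$.

\medskip
\noindent\textbf{Step 2: the upper bound.}
Put $\eta=j^{-C_1}\lambda^{-j}$. The determinant of $\eta+iJ$, restricted to $[0,n)$, is the upper left entry of $T_{n-1}\cdots T_0$, where
\[
 T_n=\begin{pmatrix}\eta&1\\t_n^2&0\end{pmatrix}.
\]
Let $T(\theta)=T_{2N-1}\cdots T_0$. Submultiplicativity gives
\begin{equation}\label{eq:logdet}
 \int\log|\eta+ix|\,dN(x)\le\frac1{2N}\log\sup_\theta\|T(\theta)\| .
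\end{equation}
Put $p_n=\prod_{0\le i<n}t_{2i}^2$ and $q_n=\prod_{0\le i<n}t_{2i+1}^2$, so that $w_n=p_n/q_n$. Direct multiplication shows that
\[
 T_{2n+1}T_{2n}\begin{pmatrix}p_n&0\\0&q_n\end{pmatrix}
 =\begin{pmatrix}p_{n+1}&0\\0&q_{n+1}\end{pmatrix}
 \begin{pmatrix}1&\eta v_n\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\\eta w_n&1\end{pmatrix}.
\]
Conjugating the unipotent factors by $\operatorname{diag}(\sqrt{B/A},1)$, we obtain
\[
 \|T(\theta)\|\le\max(p_N,q_N)\,\max\bigl(\sqrt{A/B},\sqrt{B/A}\bigr)\,e^{2\eta\sqrt{AB}} .
\]
The orbit of $2\alpha$ has discrepancy $O(N^{-1}\log N)$. Koksma's inequality, applied to $\log\max(s,N^{-2})$, therefore gives $p_N,q_N\le e^{Cj^2}$. Since $A\ge1$ and $B\ge1/4$, the bound \eqref{eq:AB} gives $\|T(\theta)\|\le e^{Cj^2}$ at good phases.

Now $T$ is a trigonometric polynomial of degree at most $2N$, and every phase lies within $1/(8\pi N)$ of a good one. By Bernstein's inequality, $\sup\|T\|\le2e^{Cj^2}$. By the Thouless formula, $\int\log|x|\,dN(x)$ is the Lyapunov exponent of $H_{\alpha,\theta}$ at energy zero, so it is nonnegative. Thus \eqref{eq:logdet} gives
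\begin{equation}\label{eq:upper}
 \frac{\log2}2\,\cN(\eta)\le\frac12\int\log\Bigl(1+\frac{\eta^2}{x^2}\Bigr)dN(x)\le Cj^2\eps^{-j}.
\end{equation}

\medskip
\noindent\textbf{Step 3: the lower bound.}
Let $U$ be an open interval on which $h_*\ge c$. By minimality of the rotation, there are integers $m_1,m_2$ with $m_1>2C_0+2$ and $m_2-m_1>2C_0+2$, and an interval $I$, such that
\[
 I+\tau_k,\qquad I+m_1\beta_k,\qquad I+\tau_k+m_2\beta_k
\]
all lie in $U$. After shrinking $I$, we may assume the following whenever $\xi_m\in I$: the numbers $R_k(\xi_m)$, $w^{(k)}_{m+m_1}/w^{(k)}_m$ and $v^{(k)}_{m+m_2}/v^{(k)}_m$ are all at least $c$. Only finitely many choices are needed as $j$ varies.

For each $m$ with $\xi_m\in I$, apply Lemma~\ref{lem:weights}(1) at $m$, $m+m_1$ and $m+m_2$. With \eqref{eq:growth}, this gives three disjoint intervals $W_-<W_0<W_+$ of integers, within a range of length $C\ell_k$, such that
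\[
 \sum_{n\in W_\pm}v_n\cdot\sum_{n\in W_0}w_n\ge c\lambda^{2j}.
\]
Let $g_n$ rise from $0$ to $1$ across $W_-$ and fall back to $0$ across $W_+$, with increments $g_{n+1}-g_n$ proportional to $v_n$ on each of them and zero elsewhere. Put $f_{2n}=g_n\psi_n$ and $f_{2n+1}=0$. Then
\[
 \|Jf\|^2=\sum_n\frac{(g_{n+1}-g_n)^2}{v_n}
 =\frac1{\sum_{W_-}v_n}+\frac1{\sum_{W_+}v_n},\qquad
 \|f\|^2\ge\sum_{W_0}w_n .
\]
So $\|Jf\|\le C\lambda^{-j}\|f\|$. The set of $m$ with $\xi_m\in I$ has density at least $c$. After thinning it, we obtain at least $c/\ell_k$ such vectors per site, with mutually separated supports. The min--max principle gives
\begin{equation}\label{eq:lower}
 \cN(C\lambda^{-j})\ge c\,\eps^{-j}.
\end{equation}
Since $\cN$ is monotone, \eqref{eq:upper} and \eqref{eq:lower} imply \eqref{eq:main}.
\end{proof}

\section{Algebraicity, the golden mean and an edge conjecture}\label{sec:arith}

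\subsection{Real-multiplication values}

We use the modular quantum dilogarithm $\Phi_{A,m,n}(z;\omega)$, for $A\in\mathrm{SL}_2(\Z)$, through the following results of Radchenko and Wheeler \cite{RW}. Write $\phi(z;\omega)=\Phi_{S,0,0}(z;\omega)$, where $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
\begin{enumerate}
\item[(a)] For real $z$ and $\beta>0$, we have $|\gamma_\beta(z)|^{-1}=|\phi(z/\beta-1;1/\beta)|$ \cite[\S2.3]{RW}.
\item[(b)] Let $A=\prod_{i=1}^r\left(\begin{smallmatrix}n_i&-1\\1&0\end{smallmatrix}\right)$ with integers $n_i\ge2$. Let $\omega_{i-1}=n_i-1/\omega_i$ and $y_{i-1}=y_i/\omega_i$. For any integers $m_0,\dots,m_r$,
\[
 \Phi_{A,m_r,m_0}(y_r;\omega_r)=\prod_{i=1}^r\phi(y_i+m_i\omega_i-m_{i-1};\omega_i)
\]
\cite[Proposition~2(ii)]{RW}.
\item[(c)] Suppose also that $\omega_0=\omega_r=\omega>1$ is irrational, and that $y_0+m_0\omega\equiv y_r+m_r\omega$. If $y_r\notin\Z+\omega\Z$, the value in (b) is algebraic \cite[Theorem~1 and \S2.2]{RW}. If $y_r\in\Z+\omega\Z$, its squared modulus is $(\omega_1\cdots\omega_r)^{\pm1}$, by the quasi-periodicity and reflection formulas of \cite[\S2.2]{RW}.
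\end{enumerate}

\begin{lemma}\label{lem:rm}
Let $\beta_k\in(0,1)$ be irrational and $z_k>0$, for $k\in\Z/r\Z$. Suppose that $\beta_{k+1}\equiv-1/\beta_k$ and $z_{k+1}\equiv(z_k-1)/\beta_k$. Then $\prod_k\gamma_{\beta_k}(z_k)^2$ is algebraic.
\end{lemma}
\begin{proof}
Put $\omega_k=1/\beta_k$ and $\zeta_k=z_k/\beta_k-1$. Then $\omega_{k-1}=n_k-1/\omega_k$ with $n_k\ge2$, and $\zeta_{k-1}\equiv\zeta_k/\omega_k$. Take $y_r=\zeta_r$ and $m_r=0$. Given $\zeta_i\equiv y_i+m_i\omega_i$, define the integer $m_{i-1}$ by $\zeta_i=y_i+m_i\omega_i-m_{i-1}$. Dividing by $\omega_i$ gives $\zeta_{i-1}\equiv y_{i-1}+m_{i-1}\omega_{i-1}$, so the recursion continues down to $i=0$. The equality $\zeta_0=\zeta_r$ gives the congruence in (c). By (a) and (b), the product equals $|\Phi_{A,m_r,m_0}(y_r;\omega_r)|^{-2}$, which is algebraic by (c).
\end{proof}

\begin{theorem}\label{thm:algebraic}
For a direct system and suitable cutoffs, $\lambda$ is algebraic.
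\end{theorem}
\begin{proof}
Choose the $\sigma_k$ generic and $\vartheta$ narrow. Then the cutoffs take only the values $0$ and $1$ on the cycles of length $P$ and $2P$. Along a cycle $(x_k)$, each of the sequences
\[
 x_k-a_k,\qquad b_k-x_k,\qquad b_k+\beta_k-1-x_k
\]
satisfies the congruence of Lemma~\ref{lem:rm}, and it is positive wherever it occurs in a nonzero term of Lemma~\ref{lem:trace}. So $\tr\cL^j$ and $\tr\cM^j$ are algebraic for $j=1,2$. By Proposition~\ref{prop:quotient}, the characteristic polynomial of $\overline\cL$ has algebraic coefficients. By Proposition~\ref{prop:perron}, $\lambda$ is one of its roots.
\end{proof}

\subsection{The golden mean}

Let $\alpha=\varphi^{-1}$, and put
\[
 \beta=\varphi^{-3},\qquad b=-a=\varphi/2,\qquad \tau=\varphi^{-2}.
\]
We shall use the relations
\begin{equation}\label{eq:golden}
 \beta^{-1}=4+\beta=2\varphi+1=2\varphi^2-1,\qquad
 \Omega=2/\varphi=\varphi-\tau,\qquad \varphi+\tau=2,\qquad 1-\beta=2\tau .
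\end{equation}
Since $(b-1)/\beta=a$ and $(a+1)/\beta=b$, the datum $D=(\beta,a,b)$ satisfies $(D')^\flat\equiv D$. The constant sequence $D$ is therefore a system for $\alpha$, with $P=1$ and $\eps=\varphi^3$. We take $\sigma=-1/2$ and $\vartheta$ narrow. Here $\cL=L$ and $\cM h=-(Mh)(\cdot-\beta)$.

One special value is needed. The same unit occurs in Shintani's examples for $\Q(\sqrt5)$ \cite{Shintani}. We derive the value by the method of \cite{HLLPR}, from the following case of the integral of Belousov, Sarkissian and Spiridonov \cite[(2.17)]{BSS}:
\begin{equation}\label{eq:BSS}
 \int_{y-i\infty}^{y+i\infty}\gamma(z)\gamma(t-z)\,dz=i\sqrt\beta\,\gamma(t)\,\gamma\Bigl(\frac{\Omega-t}2\Bigr)^2
 \qquad(0<y<t<\Omega).
\end{equation}

\begin{lemma}\label{lem:value}
Put $G(x)=\gamma(b+x)\gamma(b-x)$ and $X=G(0)$. Then $G(\pm1/(2\varphi))=1$ and $X=\varphi+\sqrt\varphi$.
\end{lemma}
\begin{proof}
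Equation~\eqref{eq:gamma} gives $\gamma(1/2)=2^{-1/2}$ and $\gamma(1+\beta/2)=2^{1/2}$. The product of these is $G(\pm1/(2\varphi))$. Put $y=\Omega-b=(1+3\beta)/4$, so that $\gamma(y)^2=1/X$. Since $y/\beta=2-(y-\beta)$,
\[
 G(1/\varphi)=\gamma(y+1)\gamma(y-\beta)
 =\frac{\sin(\pi y/\beta)}{\sin\pi(y-\beta)}\,\gamma(y)^2=-\frac1X .
\]

By \eqref{eq:gamma} and \eqref{eq:golden}, we have $\gamma(z+\Omega)=2(\cos2\pi\varphi^2z-\cos2\pi\varphi z)\gamma(z)$. Apply this at $z=b+x$ and at $\tau-z=b-x-\Omega$. The terms with $\varphi^2$ cancel because $\varphi^2\tau=1$, and we are left with
\[
 G(x+\Omega)-G(x)=4\sin(\pi/\varphi)\,\sin(2\pi\varphi x)\,\gamma(z)\gamma(\tau-z).
\]
Now integrate $G(x)/\sin(2\pi\varphi x)$ around the strip $-\frac12<\operatorname{Re}x<-\frac12+\Omega$. The function $G$ is holomorphic there and is $O(e^{\pi\varphi|\operatorname{Im}x|})$, so the horizontal sides do not contribute. The denominator has period $\Omega$, and its zeros in the strip are $j/(2\varphi)$ for $j=-1,0,1,2$. The residue theorem and \eqref{eq:BSS} give
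\[
 \frac i\varphi\Bigl(X-2-\frac1X\Bigr)=4\sin(\pi/\varphi)\cdot i\sqrt\beta\,\gamma(\tau)\gamma(y)^2 .
\]
Since $\tau+\beta=\Omega/2$, we have $2\sin(\pi/\varphi)\gamma(\tau)=\gamma(\Omega/2)=1$. Hence $(X-1)^2=2+2/\sqrt\varphi$, and the only positive solution is $\varphi+\sqrt\varphi$.
\end{proof}

\begin{theorem}\label{thm:golden}
For this system, the eigenvalues of $\overline\cL$ are $\lambda$ and $-\varphi^3/\lambda$, and their sum is $2\varphi^4$. Consequently $\lambda=\varphi^4+\sqrt{\varphi^8+\varphi^3}$.
\end{theorem}
\begin{proof}
\textbf{Step 1: the trace.}
The cycles for $\cL$ are the points $j/(2\varphi)$. Those in the support of $\chi$ are $0$ and $\pm1/(2\varphi)$, where $u=G^2$ takes the values $X^2$, $1$ and $1$. The cycles for $\cM$ are the points $j/(2\varphi)-1$. Only $-\tau$ lies in the support of $\chi_1$, and $u_1(-\tau)=\gamma(\Omega-b)^4=X^{-2}$. Since $X+X^{-1}=2\varphi$, Lemma~\ref{lem:trace} and \eqref{eq:lefschetz} give
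\[
 \tr\overline\cL=\frac{X^2+2+X^{-2}}{1-\beta}=2\varphi^4 .
\]

\medskip
\noindent\textbf{Step 2: a dual eigenvector.}
Regard the measure $\nu$ of Proposition~\ref{prop:perron} as a periodic distribution. Conformality reads
\begin{equation}\label{eq:conformal}
 s(x-a)\nu(x)=s(x+\beta-b)\nu(x+\beta).
\end{equation}
Put $\rho=\nu(\cdot+\tau)$. Since $\tau-a\equiv-b$ and $\tau+\beta-b\equiv-a$, equation~\eqref{eq:conformal} is equivalent to $\delta\rho=0$.

By \eqref{eq:conformal} at the point $x/\beta$ and the second shift equation, the distribution $u(x)\nu(x/\beta)$ on $(a,b)$ agrees with its translate by $1$ wherever both are defined. The integer translates of $\chi$ sum to $1$, so $\cL^*\nu=\lambda\nu$ becomes
\[
 \lambda\beta\,\nu(x)=u(x)\nu(x/\beta)\qquad(a<x<b).
\]
The reflection formula and \eqref{eq:golden} give $u_1(x)u(x+\tau)=1$. Hence
\[
 \lambda\beta\,u_1(x)\rho(x)=\nu(x/\beta+\varphi)
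\]
near the support of $\chi_1$. Summing over $\beta\Z$ gives $\lambda\beta\,M\rho=\nu(\cdot+\varphi)$. Since $\varphi-\beta\equiv\tau$, we conclude that
\[
 \cM\rho=\mu\rho,\qquad \mu=-\frac1{\lambda\beta}=-\frac{\varphi^3}\lambda .
\]

\medskip
\noindent\textbf{Step 3: the second eigenvalue.}
Let $\Pi$ be the projection onto the frequencies $n\ge0$, and put $g=\delta\Pi\rho$. This is a trigonometric polynomial, because $\delta\rho=0$ and $\delta$ is tridiagonal in the Fourier basis. By \eqref{eq:decay} for $\chi_1u_1$, the entries of $\cM\Pi-\Pi\cM$ are $O(\exp(-c(|m|+|n|)^{1/2}))$. The Fourier coefficients of $\rho$ are bounded, so $\cM\Pi\rho-\mu\Pi\rho\in\cH$. The identity $\cL\delta=\delta\cM$ holds on distributions, and therefore
\[
 (\cL-\mu)g\in\delta\cH .
\]
It remains to show that $g\notin\cR$.

Suppose that $g\in\cR$. By Proposition~\ref{prop:quotient}, $g=\delta h$ for some $h\in\cH$. Then $\nu'=(\Pi\rho-h)(\cdot-\tau)$ satisfies \eqref{eq:conformal}. For the numbers $\nu'_n=\nu'(e_n)$, this is the recurrence
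\[
 \sin\pi(n\beta+\varphi)\,\nu'_{n+1}+\sin\pi(n\beta-\varphi)\,\nu'_{n-1}=2\sin(\pi n\beta)\,\nu'_n .
\]
It is invariant under $n\mapsto-n$, and at $n=0$ it gives $\nu'_1=\nu'_{-1}$. So every solution is even. The negative frequency part of $\nu'$ lies in $\cH$, and hence so does $\nu'$. Thus $\Pi\rho\in\cH$, and $\rho\in\cH$ because $\rho$ is real. This contradicts the injectivity of $\delta$.

So $\mu<0$ is a second eigenvalue of $\overline\cL$. Since $\dim\cH/\cR\le2$, Step~1 gives $\lambda-\varphi^3/\lambda=2\varphi^4$.
\end{proof}

\begin{corollary}
For the golden mean, $\lambda^2=196.29\ldots$ is the largest root of \eqref{eq:P6}, and $\kappa$ is transcendental.
\end{corollary}
\begin{proof}
The numbers $\lambda^2$ and $\mu^2$ are the roots of $z^2-(98+44\sqrt5)z+9+4\sqrt5$. The norm of this polynomial to $\Q$ is \eqref{eq:P6}, and the roots of its conjugate have modulus less than $1$. The number $\varphi^8+\varphi^3$ has norm $-11$, so $\lambda$ and $\mu$ are conjugate over $\Q(\sqrt5)$. Since $|\mu|\ne\lambda$, no positive power of $\lambda$ lies in that field. Thus $\kappa$ is irrational, and it is transcendental by the Gelfond--Schneider theorem.
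\end{proof}

\subsection{A conjecture at the edge}

In the form of Theorem~\ref{thm:main}, the second numerical prediction of \cite{KK,Koch21} reads as follows.

\begin{conjecture}
Let $\alpha=\varphi^{-1}$, and let $E_*$ be the top of the spectrum. Then
\[
 \lim_{E\to0^+}\frac{\log dN([E_*-E,E_*])}{\log E}=\frac{3\log\varphi}{\log\lambda_*},
\]
where $\lambda_*$ is the positive root of $z^2-2\sqrt5\,\varphi^4z-\varphi^3$.
\end{conjecture}

\begin{remark}[Scope of the method]
The quadratic polynomial in the conjecture is a factor of $z^4-30z^3-24z^2-10z-1$. It has the same constant term as the polynomial $z^2-2\varphi^4z-\varphi^3$ of Theorem~\ref{thm:golden}, which suggests that a two-dimensional quotient also governs the edge. Our proof does not reach that case, because it relies on the product form of the zero-energy solution. At the center, we have determined the exponent of the density of states. We have not proved that the rescaled spectra converge, nor have we analyzed the linearization of the renormalization operator of \cite{KK}.
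\end{remark}

\end{document}
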